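# Treedepth, pathwidth and treewidth in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized algorithms that compute the treedepth, pathwidth and treewidth of an arbitrary $n$-vertex graph exactly in time $2^{o(n)}$. The same bound holds for directed feedback vertex set. All four results follow from one theorem on placing vertices into bins subject to order constraints.

## 1. Introduction

Fomin, Giannopoulou and Pilipczuk [1] gave the first algorithm for treedepth that beats the $2^n$ subset dynamic program. The best bounds known to us for this problem and its relatives on general graphs are all exponential:

| Problem | Time | Source |
|---|---|---|
| Treedepth | $O(1.9602^n)$ | Fomin, Giannopoulou, Pilipczuk [1] |
| Treewidth | $O(1.7347^n)$ | Fomin, Villanger [2] |
| Pathwidth | $O(1.89^n)$ | Kitsunai et al. [3] |
| Directed feedback vertex set | $O^*(1.9977^n)$ | Razgon [4] |

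The Exponential Time Hypothesis (ETH) would rule out time $2^{o(n)}$ for treewidth and treedepth [5, 6]. In October 2026, preprints by OpenAI [7] and by Claude (Anthropic) [8] refuted ETH. As stated in [9, Theorem 2.2], their algorithms solve sparse constraint problems on $N$ Boolean variables in time $2^{O(N/\sqrt{\log N})}$.

A vertex ordering takes $\Theta(n\log n)$ bits, so a direct encoding does not even match $2^n$. Koana, Kumabe and Nederlof [9] overcame the corresponding obstacle for Hamiltonicity and $k$-Set Cover. We overcome it for the width parameters.

**Theorem 1.** There are randomized algorithms that, in time $2^{o(n)}$ and with probability at least $2/3$, compute

- the treedepth, pathwidth and treewidth of any $n$-vertex graph, with optimal decompositions;
- a minimum feedback vertex set of any $n$-vertex digraph.

On inputs with $m$ edges, cutwidth and minimum feedback arc set can be computed in randomized time $2^{o(n+m)}$.

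The last two problems are the ones posed in [1]. We do not settle them on dense graphs. We make no attempt to optimize the $o(n)$ terms.

**Method.** Section 2 states a general layout theorem, and Section 3 derives Theorem 1 from it. Treewidth needs an additional structural result (Lemma 4). The layout theorem is proved in Sections 4–6. An exchange argument shows that some solution has a short description that can be decoded locally (Lemma 9). An algebraic algorithm then searches over such descriptions (Lemma 7).

**Credit.** The algebraic Lemma 6 contains a randomized refutation of ETH, a result that belongs to [7, 8]. We need a version whose equations involve many parties, so we prove it from scratch. We know [7, 8] only through secondary accounts such as [9]. Our proof may overlap with theirs, and we claim no priority for Section 4.

We also use several classical ideas:

- low-degree approximation and its link to low rank (Razborov, Smolensky, Alman–Williams);
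- shifting (Baker) and degree splitting (Croot–Lev–Pach);
- sparse parity checks (Gallager) and colour coding (Alon–Yuster–Zwick);
- Borůvka's merging process;
- container-style sparsification and blockwise encoding, as in [9].

To *guess* means to try all possibilities. It suffices to obtain time $O(2^{\varepsilon n})$ for every $\varepsilon>0$. All constants are computable from $\varepsilon$, so $\varepsilon$ can then be made to decrease slowly with $n$.

## 2. The layout theorem

Fix integers $c,h$ and put $z=2^h$. A *$(c,h)$-instance of size $n$* consists of the following.

1. A loopless digraph on a set $V$ of at most $cn$ vertices. Each vertex has one of at most $cz$ *colours*, and each arc has one of at most $c$ *kinds*.
2. At most $cz$ *bins* and at most $c$ *roles*. A *state* is a pair (bin, role). Let $\Sigma$ be the set of states.
3. For each kind $a$, functions $\ell_a,r_a:\Sigma\to\mathbb Q$ with two properties:
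   - **(T)** $\ell_a(\sigma)=r_a(\sigma')$ only if $\sigma$ and $\sigma'$ have the same bin.
   - **(M)** The bins are partitioned into at most $ch$ sequences, called *chains*. For each fixed role, all $\ell_a$ and $r_a$ are nondecreasing along every chain.
4. A test for each bin, and a component test, described below.

Let $f:V\to\Sigma$. An arc $u\to v$ of kind $a$ is *strict*, *tight* or *violated* according as $\ell_a(f(u))$ is less than, equal to or greater than $r_a(f(v))$. The *tight components* are the weak components of the spanning subdigraph of tight arcs. By (T), each lies in one bin.

The *content* of a bin is the digraph of its vertices and tight arcs, decorated with colours, roles and kinds. A bin test sees only the isomorphism type of the content. The component test sees the actual vertices of a tight component and their roles. On $m$ vertices, each test takes time at most $c^mn^c$.

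We call $f$ a *solution* if

- no arc is violated;
- every bin has at most $cn/z$ vertices and passes its test;
- every tight component passes the component test.

**Theorem 2.** For all $c$ and $\varepsilon>0$ there is $h_0$ such that the following holds for every fixed $h\ge h_0$. Given a solvable $(c,h)$-instance of size $n$, a solution can be found with probability at least $2/3$ in time $O(2^{\varepsilon n})$.

A returned solution can be verified, so the applications have no false positives.

## 3. Proof of Theorem 1

For the width parameters, assume that $G$ is connected and fix a target value $k$. Write $N(A)$ and $N[A]$ for open and closed neighbourhoods. Unless specified, the component test accepts everything.

### 3.1 Elimination trees as layouts

An *elimination tree* is a rooted tree $T$ on $V(G)$ in which every edge of $G$ joins an ancestor to a descendant. Let $T_v$ be the vertex set of the subtree at $v$.

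A *$z$-spine* is a nonempty ancestor-closed set $Z$ with $|T_v|\le n/z$ for all $v\notin Z$. Each component of $G-Z$ *hangs from* its lowest ancestor in $Z$.

Form the *item tree* from $T[Z]$ as follows. Replace each $v\in Z$ by a downward path consisting of $v$ and then one node for each component hanging from $v$. Attach the spine children of $v$ to the bottom of this path.

A *branch* is a maximal downward path in which every node except the last has exactly one child. A tree with $K$ leaves has fewer than $2K$ branches. Cut each branch of the item tree greedily into segments containing at most $2n/z$ vertices, all but the last containing at least $n/z$. These segments are the bins. They form a *bin tree*, whose shape the algorithm guesses.

Number the bins in preorder, always visiting last a child with the largest subtree (the *heavy* child). Let $p(\beta)$ be the number of bin $\beta$, and let $q(\beta)$ be the largest number in its subtree. There are two roles:

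$$\text{spine: }(\ell_0,r_0)=(p(\beta),\,q(\beta)+\tfrac12),\qquad \text{hanging: }(\ell_0,r_0)=(p(\beta),\,p(\beta)).$$

Replace each edge of $G$ by two opposite arcs of kind $0$. Property (T) holds, and the definitions give:

> **(E)** Neither arc of an edge is violated if and only if its ends share a bin, or one end is a spine vertex whose bin is a proper ancestor of the other's bin. Within a bin, an edge yields a tight arc exactly when it has a hanging end.

### 3.2 Treedepth

Suppose $T$ has height at most $k$. Take $Z=\{v:|T_v|>n/z\}$. This spine has fewer than $z$ leaves, so there are at most $3z$ bins.

Group the bins by the number of non-heavy edges on their root path, and list each group in preorder. There are $O(h)$ groups. Two bins in one group either have disjoint subtrees or have the same value of $q$. Hence the groups are chains, and (M) holds.

Guess the number $s_\beta$ of spine vertices in each bin. Let $d_\beta$ be the sum of these numbers over the proper ancestors of $\beta$. The test for $\beta$ requires exactly $s_\beta$ spine vertices and $d_\beta+s_\beta\le k$. It also requires an ordering of these vertices such that every component $C$ of the bin's hanging vertices satisfies

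$$d_\beta+j(C)+\operatorname{td}(G[C])\le k.$$

Here $j(C)$ is the last position of a neighbour of $C$ in the ordering, or $0$ if there is none. By (E), the content contains all the information needed. The treedepths are computed by subset dynamic programming. The ordering problem is the deadline problem MOID of [1], solved by sorting deadlines.

The tree $T$ gives a solution. Conversely, given a solution, arrange the spine vertices of each bin as a path and join these paths along the bin tree. Attach an optimal elimination tree of each hanging component below its lowest neighbour. By (E), this gives an elimination forest of height at most $k$. Theorem 2 completes the proof for treedepth.

### 3.3 Pathwidth, and treewidth with few branches

We recall standard facts (see [10]). To *eliminate* a vertex is to make its neighbourhood a clique and delete it. After a set $S$ has been eliminated, the neighbourhood of $v$ is $N(Q)$, where $Q$ is the component of $G[S\cup\{v\}]$ containing $v$.

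Call $S$ *feasible* if it can be eliminated so that each vertex has at most $k$ neighbours at its turn. Feasibility is decidable in time $2^{|S|}n^{O(1)}$. A set is feasible if and only if its components are, and $\operatorname{tw}(G)\le k$ if and only if $V(G)$ is feasible.

The *width* of an elimination tree is $\max_v|N(T_v)|$. If the width is at most $k$, every $T_v$ is feasible. If $\operatorname{tw}(G)\le k$, the sets $Q$ of an optimal ordering form an elimination tree of width at most $k$ in which every $T_v$ is connected.

**Lemma 3.** For all $K$ and $\delta>0$ there are $z=z(K,\delta)\ge K$ and an $O(2^{\delta n})$-time algorithm with the following property. Suppose $G$ has at most $n$ vertices and an elimination tree of width at most $k$ with a $z$-spine having at most $K$ leaves. Then, with probability at least $2/3$, the algorithm finds an ordering showing that $V(G)$ is feasible.

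*Proof.* For each vertex $w$ and spine leaf $b$, create a *token* $(w,b)$ of colour $b$. Add arcs $x\to(w,b)$ of kind $b$ for all $x\in N[w]$. The words "spine" and "hanging" will refer only to vertices of $G$.

Insert the tokens into the item tree before cutting it into bins. Let $v$ be the lowest vertex on the root path of $b$ with $w\in N[T_v]$. Insert $(w,b)$ on the edge just above the next spine vertex of this path. If $v=b$, insert it at the very bottom. Then every spine vertex $u$ on this path has exactly $|N[T_u]|$ tokens of colour $b$ below it. There are $O(Kz)$ bins.

Identify the spine leaves with the leaves of the bin tree. For a bin on the root path of $b$, set both $\ell_b$ and $r_b$ to its depth. For any other bin, set $r_b=-1$ and $\ell_b=d+\frac12$, where $d$ is the depth of its lowest ancestor on that path. Property (T) holds. Property (M) holds with the branches of the bin tree as chains.

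Guess the number of vertices of $G$, and of tokens of each colour, in every bin. The bin tests enforce these numbers. Fix a leaf $b(\beta)$ in the subtree of each bin $\beta$. The test for $\beta$ also asks for an ordering of its content with three properties:

1. Each hanging component is consecutive and precedes its spine neighbours.
2. For each tight arc into a token, the token precedes the tail.
3. Every spine vertex $v$ satisfies $t_v-|A_v|\le k$.

Here $A_v$ consists of the vertices of $G$ that lie in proper descendant bins of $\beta$, or in $\beta$ up to and including $v$. The number $t_v$ counts the tokens of colour $b(\beta)$ in the same places. This test is a subset dynamic program.

The component test requires the hanging vertices of a tight component to form a feasible set. The constant $c$ depends only on $K$, so Theorem 2 supplies $z$.

*The given tree yields a solution.* Order each bin from bottom to top. No vertex of $N[w]$ lies below the token $(w,b)$. Each such vertex therefore lies above the token, or in a side branch that leaves the path above it. Branching occurs only at the bottom of a bin, so no token arc is violated. Properties 1 and 2 hold by construction. Finally $A_v=T_v$ and $t_v=|N[T_v]|$, which gives property 3.

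*A solution yields an ordering.* Eliminate all hanging vertices first. This set is feasible by (E) and the component test. Then process the bins from the leaves upward, eliminating spine vertices in the orders found by the tests.

Consider the turn of $v$ in bin $\beta$. All of $A_v\setminus\{v\}$ has been eliminated. By (E) and property 1, $N(A_v)$ consists of spine vertices not yet eliminated. So $v$ has at most $|N(A_v)|$ neighbours. The token arcs and property 2 force $t_v$ to count $(w,b(\beta))$ for every $w\in N[A_v]$. Hence $|N(A_v)|\le t_v-|A_v|\le k$. ∎

**Pathwidth** is the least $k$ for which some vertex ordering has $|N(A)|\le k$ for every prefix $A$ [11]. Use the construction above with $K=1$, and let the tests reject hanging vertices. The sets $A_v$ are then exactly the prefixes, so the same proof applies.

### 3.4 Treewidth in general

Fix a small $\delta>0$ with $1/\delta$ an integer. Define

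$$K_1=1/\delta,\qquad z_i=z(K_i,\delta),\qquad K_{i+1}=z_i/\delta.$$

**Lemma 4.** In time $2^{O(\delta\log(1/\delta)n)}$ one can list vertex sets with the following property. If $\operatorname{tw}(G)\le k$, then for some listed set $W$ and some $i\le1/\delta$:

- the components of $G[W]$ are feasible and have at most $\delta n$ vertices each;
- the graph obtained by eliminating $W$ satisfies the hypothesis of Lemma 3 with $K=K_i$.

*Proof.* Take an elimination tree of width at most $k$ with connected subtrees. Call a subtree $A$ *wide* if $|N[A]|>k+1$, and *narrow* otherwise. Replace each maximal narrow subtree by a path on the same vertices. The width stays at most $k$, and the wide subtrees keep their connected vertex sets.

Give index $i$ a *charge* consisting of two kinds of vertices:

- all $v$ with $|T_v|\in(n/K_{i+1},\,n/K_i]$;
- all vertices of minimal wide subtrees whose size lies in this interval.

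Minimal wide subtrees are disjoint, so the charges sum to at most $2n$. Fix $i\le1/\delta$ with charge at most $2\delta n$.

Let $Z=\{v:|T_v|>n/K_i\}$, which has fewer than $K_i$ leaves. Call a maximal subtree outside $Z$ *medium* if it has more than $n/z_i$ vertices. There are fewer than $z_i$ medium subtrees. Let $W$ be their union. The first assertion holds because each medium subtree is feasible and has at most $n/K_i$ vertices.

Eliminating a medium subtree $A$ adds edges only between ancestors of $A$ in $N(A)$. If one of these ancestors lies in $T_v$, then $A\subseteq T_v$. Hence $T-W$ is an elimination tree of width at most $k$ for the resulting graph. It has $Z$ as a $z_i$-spine, which proves the second assertion.

It remains to give $W$ a short description. For a narrow medium subtree $A$, put $B(A)=A$. For a wide one, choose a minimal wide subtree $A_0\subseteq A$. Let $B(A)$ consist of $A_0$ and the path from its root to the root of $A$.

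In both cases, the uncharged vertices of $B(A)$ lie in one subtree of size at most $n/K_{i+1}$. Therefore

$$\sum_A|B(A)|\le 2\delta n+z_i\,n/K_{i+1}=3\delta n.$$

For wide $A$ we have $N[A_0]\subseteq B(A)\cup N(A)$. Since $|N[A_0]|>k$ and $|N(A)|\le k$, it follows that

$$|N(A)\setminus N(A_0)|\le|B(A)|.$$

Let $X_0=\bigcup A_0$ and $X=\bigcup N(A)$, both unions over wide medium subtrees. Then $|X_0|\le3\delta n$ and $|X\mathbin\triangle N(X_0)|\le6\delta n$. The wide medium subtrees are exactly the components of $G-X$ that meet $X_0$.

Thus $W$ is determined by three sets of size at most $6\delta n$: the union of the narrow medium subtrees, $X_0$, and $X\mathbin\triangle N(X_0)$. List all such triples. ∎

For each listed $W$, check the first assertion, eliminate $W$, and run Lemma 3 for every $i\le1/\delta$. This computes treewidth in time $2^{O(\delta\log(1/\delta)n)}$.

### 3.5 Feedback sets and cutwidth

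For **directed feedback vertex set**, first remove the vertices with loops, which belong to every solution. Use one chain of bins $1,\dots,z$ and two roles. A kept vertex in bin $\beta$ has $\ell=r=\beta$. A deleted vertex has $\ell=0$ and $r=z+1$. Each bin tests that its content is acyclic and has a guessed number of deleted vertices. Solutions correspond to topological orderings of the kept vertices, cut into blocks.

**Feedback arc set** is feedback vertex set in the line digraph.

For **cutwidth**, give each edge weight $2$ and each vertex $v$ weight $-\deg v$. The cut of a vertex set equals its weight plus the weight of the edges meeting it. So the cutwidth is at most $k$ exactly when the vertices and edges can be ordered, each edge before its ends, so that every prefix ending in a vertex has weight at most $k$.

Use one chain of $O(z)$ bins with $\ell=r=\beta$, and arcs from edges to their ends. Guess the weight of each bin. A bin's test checks this weight and looks for a suitable internal order. To make degrees visible to the tests, give an individual colour to each of the fewer than $2z$ vertices of degree above $(n+m)/z$. Tie every other vertex $v$ to $\deg v$ weightless dummy vertices by opposite arcs. The instance has size $n+m$.

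This proves Theorem 1, given Theorem 2.

## 4. An algebraic algorithm

From now on $c$ is fixed, $h$ is a large constant, and $n$ is large compared with $h$.

- The constants in $O(\cdot)$ and $\operatorname{poly}(h)$ depend only on $c$. The notation $\tilde O$ also hides factors $(\log h)^{O(1)}$.
- *Bounded* means $O_h(1)$, that is, bounded in terms of $c$ and $h$. *Polynomial* means $n^{O_h(1)}$.
- *Cheap* means at most $2^{\eta(h)n}n^{O_h(1)}$, where $\eta(h)\to0$ as $h\to\infty$.

We must solve the layout problem in cheap time.

For $s\in\mathbb F_2^h$, let $J_s$ be the $z\times z$ matrix over $\mathbb F_3$ defined by $(J_s\xi)_o=\xi_{o+s}$.

**Lemma 5.** For $0<\delta<1/2$ we can write $J_s=S+R$ with $\operatorname{rank}R\le\delta z$ and with $S_{o,v}=0$ whenever the Hamming distance of $o$ and $v$ exceeds $\rho=O(\sqrt{h\log(1/\delta)})$.

*Proof.* For $y\in\{\pm1\}^h$ put $\chi_s(y)=\prod_{i:s_i=1}y_i=(-1)^w$, where $w$ counts the factors equal to $-1$. By Hoeffding's inequality, $w$ lies in a fixed interval of $\rho+1$ integers for all but $\delta z$ points $y$.

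By Newton interpolation, on this interval $(-1)^w$ is an integer combination of $\binom w0,\dots,\binom w\rho$. Each $\binom wj$ is an elementary symmetric polynomial of degree $j$ in the numbers $(1-y_i)/2$. Reducing modulo $3$ gives a function $\sum_{|u|\le\rho}a_u\chi_u$ that agrees with $\chi_s$ on all but $\delta z$ points.

Put $S=\sum a_uJ_u$. The vectors $(\chi_v(y))_v$ form a basis over $\mathbb F_3$, since $z$ is invertible. Each is an eigenvector of $J_u$ with eigenvalue $\chi_u(y)$. So $J_s-S$ annihilates all but $\delta z$ of them. ∎

Consider $z$ *players*, indexed by $\mathbb F_2^h$. Player $v$ chooses an option $x_v$ from a list. A *signal* is a sum $\sum_{v\in I}\alpha_v(x_v)$, where the $\alpha_v$ are tabulated functions into $\mathbb F_3$. Each summand is an *occurrence* of its player. An *equation* requires a polynomial of degree at most $2$ in at most $\operatorname{poly}(h)$ signals to vanish.

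**Lemma 6.** Suppose each list has at most $2^{\operatorname{poly}(h)n/z}$ options, and the equations form two groups. Suppose group $i$ has at most $A_in$ equations, in which each player has at most $B_in/z$ occurrences in total. Here $A_i,B_i\ge1$ are bounded. Then satisfiability can be decided with error at most $1/10$ in time $2^{\tilde O(\kappa)n}n^{O_h(1)}$, where

$$\kappa=\sum_{i=1}^2A_i\sqrt{\frac{\log(hB_i)}{h}}.$$

*Proof.* **Step 1: make the equations local.** Fix group $i$. Classify its equations by the number of occurrences of each player. There are boundedly many classes. Deal the equations of each class cyclically to the players, and call the recipient the equation's *home*.

Player $v$ then has at most $q=B_in/z^2+O_h(1)$ occurrences in equations with a given home $o$. Call them $\alpha_{v,o,1},\dots,\alpha_{v,o,q}$, padding with zeros. For $s\in\mathbb F_2^h$ and $j\le q$ put

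$$\xi^{s,j}=\big(\alpha_{v,v+s,j}(x_v)\big)_v.$$

The summand $\alpha_{o+s,o,j}(x_{o+s})$ is coordinate $o$ of $J_s\xi^{s,j}$.

Apply Lemma 5 with $\delta=1/(hB_i)$, obtaining a radius $\rho_i$. Factor $R=R'R''$, where $R''$ has at most $\delta z$ rows. Guess all vectors $R''\xi^{s,j}$. They contain at most $zq\cdot\delta z=O(n/h)$ field elements. Enforce each guessed element by a new linear equation in one signal, and call these equations *global*.

Now substitute $J_s=S+R$ in the original equations. The terms $R\xi^{s,j}$ are known constants, which we assign to the home player. The equations of group $i$ become *local*: they involve only players within distance $\rho_i$ of the home.

**Step 2: form a polynomial.** For an equation $P_e=0$, the polynomial $Q_e=1-P_e^2$ is its indicator. Give all options independent random weights $\omega_v(x_v)$ from an extension of $\mathbb F_3$ with at least $10z$ elements. Put

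$$\Phi=\sum_x\prod_v\omega_v(x_v)\prod_eQ_e.$$

If the system is unsatisfiable, then $\Phi=0$. Otherwise $\Phi\ne0$ with probability at least $9/10$, by the Schwartz–Zippel lemma.

Choose $\lambda=O(\log h)$ so that any $z/2^\lambda$ players have at most $2^{n/h}$ joint options. Fix $b=\lfloor h/\lambda\rfloor$ disjoint blocks of $\lambda$ coordinates, and formal variables $y_1,\dots,y_b$. In each local equation with home $o$, multiply every summand of player $v$ by the product of those $y_j$ for which $v$ and $o$ differ on block $j$.

This turns $\Phi$ into a polynomial $\Phi(y)$, and we want $\Phi(1,\dots,1)$. Each $Q_e$ has degree at most $4$, so $\Phi(y)$ has total degree at most $4n\sum_iA_i\rho_i$. Hence in every monomial, some $y_j$ has exponent at most

$$\mu=\Big\lceil \frac{4n}{b}\sum_iA_i\rho_i\Big\rceil=\tilde O(\kappa n).$$

It therefore suffices to compute $\Phi(y)$ modulo $y_j^{\mu+1}$ for every $j$.

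**Step 3: evaluate.** Fix $j$. Divide the players into $2^\lambda$ *cells* according to block $j$, and split every signal into its parts in the cells. Each $Q_e$ expands into $\operatorname{poly}(h)$ monomials in these parts.

For a local equation, collect the monomials that use only the home's cell into a single term. Every other monomial is divisible by $y_j$. Modulo $y_j^{\mu+1}$, at most $\mu$ local equations can contribute one of these other monomials.

Enumerate those equations and their monomials, together with one monomial for each global equation. There are at most $h\mu$ local equations, so there are $h^{O(\mu+n/h)}$ choices.

For each choice, every factor depends on a single cell. The sum over $x$ is then a product of sums over cells, each with at most $2^{n/h}$ terms. Arithmetic on polynomials in $y_1,\dots,y_b$ takes polynomial time. This gives the stated bound. ∎

The lemma also applies to $O(z)$ players, by padding to a power of two.

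## 5. Searching over short descriptions

Let $\Gamma$ be a graph on an ordered set $V$ of $O(n)$ vertices, with maximum degree $\operatorname{poly}(h)$. Let $\Lambda$ be a set of $2^{O(h)}$ labels.

A *rule of length $m$* for a vertex $u$, where $1\le m\le h$, is a pair $(w,F)$ with $\operatorname{dist}_\Gamma(u,w)\le m$ and $F:\Lambda\to\Lambda$. A *rule book* contains at most $h^{O(m)}$ rules of length $m$ for each vertex.

A *patch* is a partial labelling $g:S\to\Lambda$ together with a rooted forest on $S$. Each non-root $u$ carries a rule $(w,F)$ from the book such that $w$ is its parent and $g(u)=F(g(w))$. The *cost* of the patch is the sum of the rule lengths plus $h$ for each root. It lies between $|S|$ and $h|S|$.

The number of patches of cost at most $t$ is at most

$$h^{O(t+n/z^2)},\tag{1}$$

and they can be listed in this time, up to a polynomial factor. To see this, assume $t\ge n/z^2$. There are $2^{O(t)}$ choices for the at most $t/h$ roots and their labels. There are $2^{O(t)}$ choices for the forest shape and the rule lengths. Given a parent, there are $h^{O(m)}$ choices for a child and its rule of length $m$.

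Suppose each player $i$ chooses a patch $g_i$ with domain $S_i$. A *probe at $u$* is a sum

$$\sum_{i:\,u\in S_i}\psi(i,g_i(u)),$$

where $\psi$ is a given function into $\mathbb F_3$.

**Lemma 7.** Suppose there are $O(z)$ players, and player $i$ has a list of patches of cost at most $t_i$, where $t_i\le\operatorname{poly}(h)n/z$ and $\sum_it_i=\tilde O(n)$. Suppose each constraint is a polynomial equation of degree at most $2$ in one or two probes, and each vertex is probed by at most $\operatorname{poly}(h)$ constraints. Then satisfiability can be decided in cheap time with error at most $1/3$.

*Proof.* **Step 1: reduce the number of constraints.** There are $M\le\operatorname{poly}(h)n$ constraints. By (1), there are at most $2^E$ joint choices of patches, for an integer $E$ with $n\le E=\tilde O(n)$.

Throw each constraint $h$ times, independently and uniformly, into $64E$ rows. We claim that, with probability at least $9/10$, every joint choice that violates a constraint makes some row sum nonzero.

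Fix a vector of constraint values with $w>0$ nonzero entries. Select $m=\min(hw,2E)$ throws of nonzero entries, and condition on all other throws. For all rows to vanish, the selected throws must produce a prescribed vector. Its support must have size at most $m$.

No row outside this support can be hit exactly once. So at least $m/2$ of the selected throws land in the support or in a row hit by an earlier selected throw. The probability of this is at most

$$2^m\Big(\frac{2m}{64E}\Big)^{m/2}=\Big(\frac m{8E}\Big)^{m/2}.$$

If $m=2E$, this equals $4^{-E}$, and we take a union bound over the $2^E$ joint choices. If $m=hw<2E$, we take a union bound over all vectors of weight $w$. It gives at most

$$\Big(\frac{2eM}{w}\cdot\frac{hw}{8E}\cdot2^{2-h}\Big)^w=\big(\operatorname{poly}(h)\,2^{-h}\big)^w.$$

Summing over $w$ proves the claim.

Split each row into pieces of at most $\lceil hM/E\rceil$ throws, and require every piece to sum to zero. When the claimed event holds, the new system is equivalent to the original. It has $\tilde O(n)$ equations, each in $\operatorname{poly}(h)$ probes, and each vertex is probed $\operatorname{poly}(h)$ times.

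**Step 2: reduce the number of occurrences.** Put $d=\lceil h^{2/3}\rceil$. In a patch of cost $t$, measure depth by summing rule lengths. Choose a residue modulo $d$, and cut each forest edge whose half-open depth interval contains an integer with that residue. Some residue cuts at most $t/d$ edges. Fix such a cutting for every listed patch.

The cost grows by a factor $O(h^{1/3})$. Every vertex is now within $\Gamma$-distance $d$ of its root, so every tree has bounded size.

Guess a partition of $V$ into intervals $V_1,\dots,V_z$. The *message* from $i$ to $j$ is the patch formed by those trees of player $i$ that are rooted in $V_j$. Guess its cost $t_{ij}$, and discard inconsistent options. We require

$$\sum_jt_{ij}=O(h^{1/3}t_i),\qquad |V_j|+\sum_it_{ij}\le\operatorname{poly}(h)\,n/z.$$

Suitable intervals exist for every joint choice, because the trees rooted at any one vertex have bounded total cost. There are polynomially many guesses.

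Add $z$ *relay* players. An option of relay $j$ specifies, for each $i$, a patch of cost $t_{ij}$ lying within distance $d$ of $V_j$. By (1), each relay has at most $2^{\operatorname{poly}(h)n/z}$ options.

The first group of equations says that each relay holds the messages actually sent to it. Number the patches of cost $t_{ij}$, and compare the sender's and the relay's numbers bit by bit. By (1), this gives $A_1=\tilde O(h^{1/3})$ and $B_1=\operatorname{poly}(h)$.

The second group consists of the equations from Step 1, with each probe computed from the relays' options. Relay $j$ occurs only in probes within distance $d$ of $V_j$. This gives $A_2=\tilde O(1)$ and $B_2=h^{O(d)}$.

Lemma 6 now applies with $\kappa=\tilde O(h^{-1/6})$. ∎

## 6. Proof of the layout theorem

Order $V$ arbitrarily and assume $|V|\ge h$, since smaller instances can be solved by brute force. Replace the values of $\ell_a$ and $r_a$ by their ranks in a common order, so that they are positive integers of size $O(z)$.

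### 6.1 Reduction to small degree

A system of *bounds* consists of values $U_a(u)$ and $L_a(u)$, each a rank or $\pm\infty$. An assignment $f$ *respects* them if $\ell_a(f(u))\le U_a(u)$ and $r_a(f(u))\ge L_a(u)$ for all $a$ and $u$.

An arc $u\to v$ of kind $a$ is *certain* if $U_a(u)\le L_a(v)$, and *uncertain* otherwise. An assignment that respects the bounds violates no certain arc.

**Lemma 8.** In cheap time one can list systems of bounds such that every solution respects one of them. In each system, the uncertain arcs have maximum degree $\operatorname{poly}(h)$.

*Proof.* Treat the kinds separately. Fix a solution, and write $\ell(u)$ and $r(u)$ for its values.

Sample a set $X$ by including each vertex with probability $h^{-2}$. Let $U(u)$ be the least $r(v)$ over out-neighbours $v\in X$, or $+\infty$ if there is none. Then $\ell(u)\le U(u)$.

Call $u\to v$ *bad* if $U(u)>r(v)$. Sort the out-neighbours of $u$ by $r$. The arc to the $j$th one is bad only if none of the first $j$ is sampled. So at most $h^2$ bad arcs leave $u$ in expectation. By Markov's inequality, some $X$ of size $O(n/h^2)$ leaves $O(h^2n)$ bad arcs. Guess this $X$ and its states.

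Let $L(v)$ be the $(h^4+1)$st largest value of $U$ among the in-neighbours of $v$, or $-\infty$ if there are too few. At most $h^4$ uncertain arcs enter each vertex. Also $L(v)\le r(v)$ unless more than $h^4$ bad arcs enter $v$.

Let $Y$ contain the vertices entered by more than $h^4$ bad arcs, and those left by more than $h^6$ uncertain arcs. Then $|Y|=O(n/h^2)$. Guess $Y$ and its states.

For $y\in Y$, set $U(y)=\ell(y)$ and $L(y)=r(y)$. Then lower $U(u)$ to at most $r(y)$ for each arc $u\to y$, and raise $L(v)$ to at least $\ell(y)$ for each arc $y\to v$.

The solution respects the new bounds. All arcs meeting $Y$ are certain, and no other arc has become uncertain. There are $2^{O(n/h)}$ guesses, and we discard those that fail the degree bound. ∎

Fix one system of bounds. A *tie value* of kind $a$ is a number attained by both $\ell_a$ and $r_a$. By (T), it belongs to a unique bin.

Let $P_\beta$ be the ordered list of vertices $u$ for which some $U_a(u)$ or $L_a(u)$ is a tie value of kind $a$ belonging to $\beta$. Each vertex lies in at most $2c$ lists. Under an assignment, call $u$ *pinned* if its bin $\beta$ satisfies $u\in P_\beta$. If the bounds are respected, then:

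> **(P)** Both ends of a tight certain arc are pinned.

Let $\Gamma$ consist of the following edges:

- the uncertain arcs, with directions ignored;
- a path through all of $V$;
- all pairs at most $h$ positions apart in some list $P_\beta$.

Then $\Gamma$ is connected and has maximum degree $\operatorname{poly}(h)$.

Let $f_0$ be a solution respecting the bounds. Keep the edges of $\Gamma$ that come from tight arcs or join two pinned vertices in the same bin. Call the resulting components *clusters*. Each lies in one bin.

A cluster is *fixed* if it has a pinned vertex or at least $h$ vertices, and *loose* otherwise. The pinned vertices of bin $\beta$ meet at most $1+|P_\beta|/h$ clusters. Hence there are $O(n/h)$ fixed clusters. By (P), each loose cluster is a tight component.

### 6.2 Some solution has a short description

**Lemma 9.** One can list polynomially many rule books on $\Gamma$, with states as labels and independently of $f_0$, such that the following holds for one of them. There is a solution $f$ respecting the bounds such that:

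1. $f$ agrees with $f_0$ on the fixed clusters, and every loose cluster is a tight component of $f$ without pinned vertices;
2. $f$ is a patch of cost $O(n\log h)$, in which every cluster is a subtree with rules of length $1$.

*Proof.* We repeatedly permute the states of isomorphic small vertex sets, so that the states on each set become a function of the state of one neighbour. We first define the rule books and then describe this process.

**Templates.** Write $\sigma\preceq\sigma'$ if every function $\ell_a,r_a$ is at most as large at $\sigma$ as at $\sigma'$. Put $H=cz$.

A *template* on a set $C$ of at most $h$ vertices consists of a partition of $C$ and a map $\tau:[H]\to\Sigma^C$ that is nondecreasing at every vertex. Its *type* records the following, with vertices identified by their ranks in $C$:

- the partition and the map $\tau$;
- the colours, bounds and arcs within $C$;
- the answers of the component test on all subsets of $C$ with all choices of roles.

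There are boundedly many types.

**Hints.** A *hint* consists of a side (left or right), an integer $j\ge0$ with $2^j\le H$, and optionally a vertex $u\in C$ (given by its rank) with a kind $a$. It defines a nondecreasing integer function $s$ on states:

$$\begin{aligned}
\text{left:}\quad&s(\sigma)=\min\{p: r_a(\tau(p)_u)>\ell_a(\sigma)\},\\
\text{right:}\quad&s(\sigma)=\max\{p:\ell_a(\tau(p)_u)<r_a(\sigma)\}-2^j+1.
\end{aligned}$$

An empty minimum is $H+1$, and an empty maximum is $0$. If no vertex is given, $s$ is the constant $1$ for the left side and $H-2^j+1$ for the right side.

**Responses.** The process will have at most $\operatorname{poly}(h)$ steps. A *class* is a triple (step, type, hint).

A *table* assigns to each class a nondecreasing function $F$ from the lexicographically ordered set $\{-H,\dots,H+1\}\times V$ to $[H]$. Such a function has at most $H$ jumps, and there are boundedly many classes. So there are polynomially many tables. We build one rule book from each.

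For a template $\tau$ on $C$, each step and hint gives a *response*

$$\varphi(\sigma)=\tau\big(F(s(\sigma),\min C)\big).$$

This is a nondecreasing map from $\Sigma$ to $\Sigma^C$. A template has $\operatorname{poly}(h)$ responses.

**The rule book.** Define *admissible* templates recursively.

- Choose a chain, and a role for every vertex of $C$. Let $\tau(p)$ put all of $C$ in the $p$th bin of the chain, repeating the last bin as needed. Use the partition $\{C\}$. This is a template by (M).
- Take admissible templates $\tau_1,\tau_2$ on disjoint sets $C_1,C_2$ of total size at most $h$. Choose $w\in C_1$ and a response $\varphi$ of $\tau_2$. Put $\tau(p)=\big(\tau_1(p),\varphi(\tau_1(p)_w)\big)$, and take the union of the partitions.

A fixed set of $m\le h$ vertices has $h^{O(m)}$ admissible templates. Indeed, there are $m^{O(m)}$ ways to split it recursively, and $O(m)$ further choices with $\operatorname{poly}(h)$ possibilities each.

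The book contains two sorts of rules for $u$.

- *Basic rules*, of length $1$: take the bin of a specified $\Gamma$-neighbour, and a specified role.
- *Response rules*, of length $|C|$: set $f(u)=\varphi(f(w))_u$. Here $C\ni u$ is connected in $\Gamma$, the vertex $w\notin C$ is a $\Gamma$-neighbour of $C$, and $\varphi$ is a response of an admissible template on $C$.

There are $h^{O(m)}$ connected sets of size $m$ containing $u$, so this is a rule book.

**The process.** We maintain a solution $f$ that respects the bounds and satisfies assertion 1. We also maintain a partition of $V$ into *units*. Each unit is a $\Gamma$-connected union of clusters, and it carries a rooted spanning tree of rules satisfied by $f$.

A unit is *active* if it has fewer than $h$ vertices and contains no fixed cluster. Every active unit $C$ also carries an admissible template $\tau$ such that:

- its partition consists of the clusters in $C$;
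- $f|_C=\tau(p)$ for some *parameter* $p$;
- every $\tau(p')$ satisfies the rules in the unit's tree.

Initially $f=f_0$, the units are the clusters, and all rules are basic. We fill in the table as the process runs, choosing unused entries arbitrarily.

There are phases $i=1,\dots,\lfloor\log_2h\rfloor$. At the start of phase $i$, every active unit has at least $2^{i-1}$ vertices. Divide the active units of size below $2^i$ into $\operatorname{poly}(h)$ groups of pairwise nonadjacent units in $\Gamma$.

Process one group per step. Its *movers* are the members that have not yet taken part in a merge in this phase. Each mover will be merged into an adjacent unit. The resulting unit is inactive or has at least $2^i$ vertices, as the next phase requires.

**One step.** Consider a mover $C$ with template $\tau$ and parameter $p$. Let $I$ be the set of $p'$ for which replacing $f|_C$ by $\tau(p')$ makes all uncertain arcs between $C$ and $V\setminus C$ strict. By monotonicity, entering arcs impose lower bounds on $p'$, and leaving arcs impose upper bounds. So $I$ is an interval, and it contains $p$.

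Choose $j$ with $2^j\le|I|<2^{j+1}$. Then $p$ is among the first $2^j$ or the last $2^j$ elements of $I$. The corresponding end of $I$ is imposed by one arc, or is an end of $[H]$. Hence there are a hint and a $\Gamma$-neighbour $w\notin C$ such that

$$p\in[s_C,\,s_C+2^j)\subseteq I,\qquad\text{where } s_C=s(f(w)).$$

In the case of an end of $[H]$, any neighbour serves as $w$.

Within each class, sort the movers by $(s_C,\min C)$. Redistribute their parameters among them in nondecreasing order. Sorting preserves coordinatewise inequalities between sequences, so each mover receives a parameter in its own interval $[s_C,s_C+2^j)$. The new parameter is a nondecreasing function of $(s_C,\min C)$. Extend this function monotonically to obtain the table entry $F$ of the class.

We check that the new $f$ is a solution satisfying assertion 1. Each mover has received the states of a mover of the same type. Thus its bounds are respected, it has no pinned vertex or violated internal arc, and its internal tight components are its clusters and pass the component test.

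Its uncertain boundary arcs are strict by the choice of $I$, because no $\Gamma$-neighbour has moved. Its certain boundary arcs are strict by (P). Finally, the content of every bin is unchanged up to isomorphism.

Now $f|_C=\varphi(f(w))$ for the response $\varphi$ of the class. Give the root of $C$ the corresponding response rule, and merge $C$ into the unit containing $w$. If the resulting unit is active, combine the templates by the recursive construction, one mover at a time. All invariants are preserved.

**Cost.** Each vertex belongs to at most one mover per phase, so the rule lengths sum to $O(n\log h)$. Every final unit contains a fixed cluster or has more than $h/2$ vertices. So there are $O(n/h)$ roots, of total cost $O(n)$. ∎

### 6.3 Finding the solution

Guess the bounds and the rule book. Extend each label by one bit, the *mark*, and allow each rule to set either value of the mark. In the solution of Lemma 9, mark the vertices of the fixed clusters. We describe this solution using two sets of players.

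There are $z$ *vertex players*, whose patches partition $V$. To construct the patches, repeatedly detach from the forest a minimal subtree that has at least $h$ vertices and splits no loose cluster. This creates $O(n/h)$ new roots. The forest has bounded degree, so all pieces have bounded size. Distribute the pieces so that each player receives $O(n/z)$ vertices.

There is also one *bin player* for each bin. It holds the fixed clusters in that bin, with basic rules.

Each of these patches costs $O(hn/z)$, and together they cost $\tilde O(n)$. Guess the cost, size and number of marked vertices of every patch. For each vertex player, also guess its *census*: the number of its loose clusters of each isomorphism type, including colours, states and tight arcs. There are polynomially many guesses.

We keep only guesses that obey these cost bounds and two counting conditions. The vertex players' sizes must sum to $|V|$. The bin players' sizes must sum to the number of vertices marked by vertex players.

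**The lists.** Each player lists the patches that agree with the guesses and pass the following checks. By (1), this takes cheap time.

- For a vertex player, the bounds are respected and no unmarked vertex is pinned. The tight components of the unmarked part have fewer than $h$ vertices, pass the component test, and match the census.
- For the player of bin $\beta$, all vertices are marked and lie in $\beta$, and all tight components pass the component test. Its tight digraph, together with all census components in $\beta$, has at most $cn/z$ vertices and passes the bin test.

**The constraints.** We impose three conditions.

(a) The number of vertex players holding each vertex is $1$ modulo $3$. Since their sizes sum to $|V|$, each vertex is held exactly once. This defines an assignment $f$ and a set of marked vertices.

(b) Encode marked states injectively as nonzero vectors of $O(h)$ bits, and unmarked states as zero. At each vertex, the sum over the vertex players must equal the sum over the bin players, modulo $3$. Then every marked vertex is held by some bin player. By the counting condition, the bin players hold exactly the marked vertices, once each, and so they agree with $f$.

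(c) The *tag* of a vertex is $0$ if it is marked, and otherwise is the index in $[z]$ of its vertex player. Every uncertain arc must be strict, or tight with equal tags at its ends.

The patches constructed from Lemma 9 satisfy these conditions.

Conversely, suppose a choice of listed patches satisfies them. Then no arc is violated. By (c) and (P), every tight arc joins two marked vertices in one bin, or two unmarked vertices of one vertex player. So the players have tested the true tight components and the true bin contents, and $f$ is a solution.

**Expressing (c) by probes.** Conditions (a) and (b) are already linear equations in probes. For an arc $u\to v$ of kind $a$, condition (c) is equivalent to the two lexicographic comparisons

$$\big(\ell_a(f(u)),\,\pm\operatorname{tag}(u)\big)\le\big(r_a(f(v)),\,\pm\operatorname{tag}(v)\big),$$

with the same sign on both sides. Each can be written as $x\le y$ for $O(h)$-bit nonnegative integers. Here $x$ is determined by the label and player of $u$, and $y$ by those of $v$.

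For each comparison and each bit position $j$, choose an independent random function $\pi$ from strings of higher-order bits to $[B]$. For every $b\in[B]$, require

$$\big[x_j=1,\ \pi(x_{>j})=b\big]\cdot\big[y_j=0,\ \pi(y_{>j})=b\big]=0.$$

Given (a), each indicator is a probe. These equations imply $x\le y$, since otherwise the highest differing bit violates one of them.

If $x\le y$, the equations for position $j$ fail only when $\pi$ maps two specified distinct strings to the same value. This has probability $1/B$. There are at most $\operatorname{poly}(h)n$ pairs of a comparison and a position. So for a suitable $B=\operatorname{poly}(h)$, a fixed valid choice of patches satisfies all the equations with probability at least $2^{-O(n/h)}$.

Repeat the random choice $2^{O(n/h)}$ times, and apply Lemma 7 each time. Majority voting reduces the error of each call to $2^{-n^2}$ at polynomial cost. When a call accepts, recover the patches by repeatedly halving the lists. The total time is cheap.

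This proves Theorem 2, and hence Theorem 1. ∎
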